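\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\HH{{\mathbb H}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\cB{{\mathcal B}}
\newcommand\cF{{\mathcal F}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cX{{\mathcal X}}
\newcommand\bu{{\mathbf u}}
\newcommand\bv{{\mathbf v}}
\newcommand\bw{{\mathbf w}}
\newcommand\bd{{\mathbf d}}
\newcommand\bff{{\mathbf f}}
\newcommand\bF{{\mathbf F}}
\newcommand\ep{\varepsilon}
\newcommand\pa{\partial}
\newcommand\jz{\langle z\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Threshold for the Prandtl expansion]
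{The Sharp Viscosity Threshold for the Prandtl Expansion in Sobolev Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q30, 35Q35, 76D10, 76E05}
\keywords{Prandtl expansion, inviscid limit, anisotropic viscosity, Sobolev spaces,
monotonic velocity field, energy method.}

\begin{abstract}
We study the inviscid limit of the two-dimensional Navier--Stokes equations with a
no-slip wall, horizontal viscosity $\nu$ and vertical viscosity $\ep^2$, both tending
to zero. We prove that the Prandtl expansion holds in $L^\infty$ for data of finite
Sobolev regularity, for as long as the boundary layer is regular and monotonic,
provided that $\nu\ge K\ep$ with $K$ large. The condition is optimal up to the
constant: for $\nu=\kappa\ep$ with $\kappa$ small, perturbations of size $\ep^N$ of a
monotonic layer can grow to order one in a vanishing time. The main step is to apply
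the good unknown of the linearized Prandtl equation to the Navier--Stokes equations,
with the pressure treated as a source.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the boundary layer of an incompressible flow whose horizontal and
vertical viscosities vanish at different rates. In $\HH=\TT\times\RR_+$, with
$\TT=\RR/2\pi\mathbb Z$, the velocity solves
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\pa_t\bu+\bu\cdot\nabla\bu+\nabla p=\nu\pa_x^2\bu+\ep^2\pa_y^2\bu,\qquad \nabla\cdot\bu=0,\\
\bu|_{y=0}=0,\qquad \bu|_{t=0}=\bu_0 .
\end{array}\right.
\end{equation}
The usual Navier--Stokes system is the case $\nu=\ep^2$. In geophysics the coefficients
are eddy viscosities and $\nu\gg\ep^2$, see \cite{CDGG}. As $\nu,\ep\to0$, Prandtl's theory predicts
\begin{equation}\label{ansatz}
\bu(t,x,y)\approx \bu^e(t,x,y)+\big(u^b(t,x,y/\ep),0\big).
\end{equation}
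Here $\bu^e$ is an Euler flow with slip velocity $U(t,x)$ on the wall, and $u^p=U+u^b$
solves the Prandtl equation in the variable $z=y/\ep$,
\begin{equation}\label{Pr}
\left\{\begin{array}{l}
u^p_t+u^pu^p_x+v^pu^p_z-u^p_{zz}=U_t+UU_x,\qquad v^p=-\int_0^zu^p_x\,dz',\\
u^p|_{z=0}=0,\qquad \lim\limits_{z\to\infty}u^p=U .
\end{array}\right.
\end{equation}

Equation \eqref{Pr} is well understood when $u^p_z>0$. Oleinik solved it by the Crocco
transformation \cite{OS}, and global results in that framework were obtained recently in
\cite{JLY}. Alexandre, Wang, Xu and Yang \cite{AWXY} found that the unknown
$\pa_z(u/u^p_z)$ removes the loss of a derivative from the linearized equation, which
gives well-posedness in Sobolev spaces by energy estimates. Masmoudi and Wong \cite{MW}
independently found a nonlinear form of this cancellation. Without monotonicity, the
linearized equation can be ill-posed \cite{GD}.

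The justification of \eqref{ansatz} is much harder. For $\nu=\ep^2$ it is known for
analytic data \cite{SC}, for data analytic near the wall \cite{Mae,KVW}, and for Gevrey
perturbations of concave layers \cite{GMM1,GMM2}. In Sobolev spaces the expansion is
unstable even for monotonic layers, because of Rayleigh and Tollmien--Schlichting waves
\cite{Gr,GGN,GN}. Sobolev results are available when another mechanism stabilizes the
layer, such as fast rotation \cite{GM} or a tangential magnetic field \cite{LXY}.

For anisotropic viscosity, Masmoudi \cite{Mas} proved convergence to the Euler flow in
$L^2$ when $\ep^2/\nu\to0$. That norm does not see the layer. The layer has been
described when $\nu$ is kept fixed \cite{Tao}, and then the limit is not the Euler
equation. If $\nu\to0$, the standard energy estimate around \eqref{ansatz} allows a
growth $e^{Ct/\nu}$, which is useless once $\nu$ is a power of $\ep$. To our knowledge,
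it has remained open whether the Prandtl expansion is valid in Sobolev spaces in any such
regime. We answer this question for monotonic layers, and we find that the threshold is
$\nu\sim\ep$, the square root of the vertical viscosity.

Let $\jz=(1+z^2)^{1/2}$. We assume that $\bu^e$ and $u^p$ exist on $[0,T]$ and satisfy,
for some constants $U_\infty$ and $c_0,C_0>0$,
\begin{equation}\label{M}
\left\{\begin{array}{l}
\bu^e-(U_\infty,0)\in C^1([0,T];H^s(\HH)),\\[1mm]
\Omega:=u^p_z\ge c_0\jz^{-\sigma},\qquad
|\pa_x^i\pa_z^j\Omega|\le C_0\jz^{-\sigma-j}\quad (i\le s,\ j\le3).
\end{array}\right.
\end{equation}
The right side of \eqref{ansatz} needs a correction of size $\ep$ to be divergence free.
Fix $\chi\in C_c^\infty([0,\infty))$ with $\chi=1$ on $[0,1]$, and put
$\nabla^\perp=(\pa_y,-\pa_x)$. For a decaying profile $h(t,x,z)$, let $I_h$ be
$\int_0^\infty h\,dz$ minus its mean in $x$, and set
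\[
\cB h=\Big(h,\ \ep\int_z^\infty h_x\,dz'\Big)\Big|_{z=y/\ep}+\ep\nabla^\perp\big(\chi(y)I_h\big),
\qquad \bu^0=\bu^e+\cB u^b .
\]
Then $\bu^0$ is divergence free and vanishes on the wall. All initial data below have
these two properties. By the solution of \eqref{NS} we mean the unique one for which
$\bu-\bu^0$ lies in the energy class.

\begin{theo}\label{main}
There are absolute constants $s$ and $\sigma_0$ with the following property. If \eqref{M}
holds with $\sigma\ge\sigma_0$, then there are $K,C>0$ such that the statements below hold whenever
\begin{equation}\label{regime}
0<K\ep\le\nu\le 1/K .
\end{equation}

(1) If $\|\bu_0-\bu^0(0)\|_{H^3}\le\ep^{21}$, the solution $\bu=(u,v)$ of \eqref{NS} satisfies
\begin{gather*}
\sup_{0\le t\le T}\big\|\bu-\bu^e-\big(u^b(t,x,y/\ep),0\big)\big\|_{L^2\cap L^\infty(\HH)}\le C\nu,\\
\big\|\ep\pa_yu|_{y=0}-\Omega|_{z=0}\big\|_{L^2((0,T)\times\TT)}\le C\nu .
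\end{gather*}

(2) Any two such solutions satisfy
\begin{equation}\label{lip}
\sup_{0\le t\le T}\|\bu-\bu'\|_{L^2\cap L^\infty(\HH)}\le C\ep^{-10}\|\bu_0-\bu_0'\|_{H^3}.
\end{equation}
\end{theo}

The lower bound on $\nu$ in \eqref{regime} cannot be weakened, apart from the constant.

\begin{theo}\label{sharp}
For every $\sigma\ge\sigma_0$ there is a shear layer $\bu^0=(u^p(t,y/\ep),0)$, which solves
\eqref{NS} and satisfies \eqref{M} on $[0,1]$, and there is $\kappa_0>0$, with the following
property. For $0<\kappa<\kappa_0$ there is $\delta_0>0$ such that, for all large integers $1/\ep$:

(1) If $\nu=\kappa\ep$ and $m,N$ are fixed, there are a solution $\bu$ of \eqref{NS} and
a time $t_\ep=O(\ep|\log\ep|)$ with
\[
\|\bu_0-\bu^0(0)\|_{H^m}\le\ep^N,\qquad \|(\bu-\bu^0)(t_\ep)\|_{L^\infty}\ge\delta_0 .
\]

(2) If $0<\nu\le\kappa\ep$, the equations linearized around $\bu^0$ have a nonzero solution with
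$\|\bu(t)\|_{L^2}\ge e^{\delta_0/\ep}\|\bu(0)\|_{H^3}$ for some $t\le1$. In particular,
\eqref{lip} fails with any power of $\ep$.
\end{theo}

\begin{rema}
No concavity, spectral stability or smallness is assumed in Theorem \ref{main}, and $T$ is
any time up to which \eqref{M} holds. The hypothesis is met by the local solutions of
\cite{MW} issued from sufficiently regular compatible data with such bounds. That paper
gives the lower bound. With the weight chosen close to its upper limit, it also gives the
upper bounds up to a factor $\jz^{1/2}$. This factor is removed by differentiating
\[
(\pa_t+U\pa_x-zU_x\pa_z)\Omega=\Omega_{zz}-u^b\Omega_x-(v^p+zU_x)\Omega_z
\]
with respect to $\pa_x$ and $z\pa_z$ and integrating along characteristics, since the
right side decays one power faster.
\end{rema}

\begin{rema}
Isotropic viscosity lies below the threshold, so Theorem \ref{main} says nothing about it.
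We do not treat exponentially decaying layers, and for $\nu\ll\ep$ we prove only the linear
growth in Theorem \ref{sharp}(2). The exponents $21$ and $10$ are not optimized.
\end{rema}

The idea of the proof is to regard the linearized Navier--Stokes equations as a linearized
Prandtl equation forced by its own pressure. The unknown of \cite{AWXY} cancels the term
that causes the growth $e^{Ct/\nu}$. At horizontal frequency $k$, the pressure gradient
generated inside the layer is only $\ep k^2$ times the perturbation, and so it can be
absorbed by the damping $\nu k^2$. This matches the known instabilities: Rayleigh waves
have $k\sim\ep^{-1}$ and growth rate $\ep^{-1}$, while Tollmien--Schlichting waves have
$k\sim\ep^{-3/4}$ and growth rate $\ep^{-1/2}$. To reach the threshold, the vorticity
created by the pressure at the wall must be split off and measured in $L^1_z$. The use of
a boundary layer cancellation in the viscous system has a precedent in \cite{LXY}, for magnetohydrodynamics.

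Section \ref{s2} contains the function spaces and the equation for the good unknown. The
uniform linear estimate is proved in Section \ref{s3}, and an approximate solution is
built in Section \ref{s4}. Theorems \ref{main} and \ref{sharp} are proved in Sections
\ref{s5} and \ref{s6}. Three technical lemmas are deferred to Section \ref{s7}.

\section{Preliminary}\label{s2}

Until Section \ref{s6}, and again in Section \ref{s7}, we assume $0<\ep\le\nu\le1$.
Constants are independent of $\ep$ and $\nu$.

\subsection{Function spaces}
Functions of $y$ and of $z$ are identified by $y=\ep z$. We write $\|\cdot\|$ for the $L^2$
norm on $(0,T)\times\HH$ with the measure $dt\,dx\,dz$, and $\|\cdot\|_y=\ep^{1/2}\|\cdot\|$
for the one with $dt\,dx\,dy$. The spaces $H^n$ refer to the variables $(x,y)$. The trace
on the wall is $f^\circ$, and $\|\cdot\|_\Gamma$ is the norm of $L^2((0,T)\times\TT)$. The Leray
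projector onto $L^2_\sigma$ is $\PP$, and $\QQ=I-\PP$. A hat denotes the $k$-th Fourier
coefficient in $x$.

For a profile $f(t,x,z)$ put $|f|_n=\sum_{j\le n}\|\jz^n\pa_x^jf\|$. Let $\cF^n$ be the space of
pairs $(\bF,f)$ with norm $\|\bF\|_{L^2(0,T;H^n)}+|f|_n$. Let $\cX^n$ be the affine space of
pairs $W=(\bw,h)$ such that $\nabla\cdot\bw=0$, $w_2^\circ=0$, $h^\circ=-w_1^\circ$ and
\[
\|\bw-(U_\infty,0)\|_{H^1(0,T;H^n)}+|h|_n+|h_t|_n+|h_z|_n+|h_{zz}|_n<\infty ,
\]
with the corresponding distance. These norms control $\jz^n\pa_x^j(h,h_z)$ in
$L^\infty_tL^2_{x,z}$ for $j\le n$. For $W\in\cX^n$ the field
\[
\bu[W]=\bw+\cB h
\]
is divergence free and vanishes on the wall. By \eqref{M} and \eqref{Pr},
$W_0=(\bu^e,u^b)$ belongs to $\cX^n$ for $n\le\min(s,\sigma)-2$.

For $\gamma\ge1$ we use the Fourier multiplier
\[
\Lambda=(\gamma-\nu\pa_x^2)^{1/2}.
\]

\begin{lemm}\label{comm}
For $|\alpha|\le1/2$ and real functions $a,f$ on $\TT$, uniformly in $\gamma$ and $\nu$,
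\[
\big|\langle\Lambda^\alpha(af_x),\Lambda^\alpha f\rangle\big|\le C\|a\|_{C^3}\|\Lambda^\alpha f\|_{L^2}^2 .
\]
\end{lemm}

\subsection{The good unknown of a monotonic layer}
Put $\eta=\Omega_z/\Omega$. Since $\Omega_t=\Omega_{zz}-u^p\Omega_x-v^p\Omega_z$, hypothesis \eqref{M} gives
\begin{equation}\label{eta}
|\pa_x^i\pa_z^j\eta|\le C\jz^{-1-j},\qquad |\pa_x^i\eta_t|\le C\jz^{-1}\qquad(i\le s-2,\ j\le2).
\end{equation}
We use the unknown of \cite{AWXY} with the normalization of \cite{MW}:
\begin{equation}\label{g}
g=\Omega\,\pa_z\Big(\frac u\Omega\Big)=u_z-\eta u .
\end{equation}

\begin{lemm}\label{hardy}
Let $u^\circ=0$, $0\le m\le\sigma$ and $j\le s-2$. At each time,
\begin{multline*}
\|\jz^{m-1}\pa_x^ju\|_{L^2_{x,z}}+\|\jz^{m}\pa_x^ju_z\|_{L^2_{x,z}}
+\sup_z\jz^{m-\frac12}\|\pa_x^ju\|_{L^2_x}\\
\le C\sum_{i\le j}\|\jz^m\pa_x^ig\|_{L^2_{x,z}} .
\end{multline*}
\end{lemm}

\begin{proof}
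From $u=\Omega\int_0^z g/\Omega$ and \eqref{M} we get $\jz^m|u|\le C\int_0^z\langle z'\rangle^m|g|\,dz'$.
The case $j=0$ follows from the Hardy and Cauchy--Schwarz inequalities. For $j\ge1$,
differentiate \eqref{g} and argue by induction, using \eqref{eta}.
\end{proof}

\begin{lemm}\label{ident}
Let $\cL=\pa_t+a\pa_x+b\pa_z-\pa_z^2-\nu\pa_x^2$ with $b^\circ=0$, and suppose that
\[
\cL u+a_xu+SV=f,\qquad V=-\int_0^zu_x\,dz',\qquad u^\circ=0 .
\]
Then
\begin{equation}\label{geq}
\cL g=(\pa_z-\eta)f+R,\qquad (g_z+\eta g+f)^\circ=0,
\end{equation}
where
\begin{equation}\label{R}
\begin{split}
R={}&-(S_z-\eta S)V-(a_z-S-2\nu\eta_x)u_x\\
&-(a_x+b_z-2\eta_z)u_z-(a_{xz}-\eta a_x+\cL\eta)u .
\end{split}
\end{equation}
\end{lemm}

\begin{proof}
Differentiation in $z$ gives
\[
\cL u_z+(a_z-S)u_x+(a_x+b_z)u_z+a_{xz}u+S_zV=f_z .
\]
Subtract $\cL(\eta u)=\eta\cL u+u\cL\eta-2\eta_zu_z-2\nu\eta_xu_x$. On the wall the equation
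for $u$ reduces to $-u_{zz}=f$, which is the boundary condition.
\end{proof}

For $u\in L^2_tH^2\cap H^1_tL^2$ and $f\in L^2$, \eqref{geq} holds in the variational sense,
with a natural boundary condition. This follows by testing the equation for $u$ against
$-(\pa_z+\eta)\varphi$. The essential point is that $S=\Omega$ annihilates the coefficient of $V$ in \eqref{R}.

\section{Stability of the linearized Navier--Stokes equations}\label{s3}

Let $\bu^a=\bu[W]$, where $W=(\bw,h)$ satisfies
\begin{equation}\label{close}
\|W-W_0\|_{\cX^6}\le C_1\nu .
\end{equation}
Write $\bu^a=(a,\ep b)$ and $a=u^p+\rho(t,x,y)+\nu r(t,x,z)$, with $\nu r=h-u^b$ and
$\rho=w_1-U+\ep\chi'I_h$. Then $a_x+b_z=0$, $|b|\le Cz$, and
\begin{equation}\label{bounds}
\sum_{j\le3}\|\pa_x^j\bu^a\|_{L^\infty}+\|\rho\|_{L^\infty_tW^{2,\infty}}
+\sum_{j\le1}\|\jz^3\pa_x^jr_z\|_{L^\infty_tL^2_zL^\infty_x}\le C .
\end{equation}
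We consider, for $\bu=(u,v)$, the problem
\begin{equation}\label{lin}
\left\{\begin{array}{l}
\pa_t\bu+\bu^a\cdot\nabla\bu+\bu\cdot\nabla\bu^a+\nabla p-\nu\pa_x^2\bu-\ep^2\pa_y^2\bu=\bff,\\
\nabla\cdot\bu=0,\qquad \bu^\circ=0,\qquad \bu|_{t=0}=0 .
\end{array}\right.
\end{equation}
With $V=v/\ep=-\int_0^zu_x\,dz'$ we have
\begin{equation}\label{F}
\bu\cdot\nabla\bu^a=(F,0)+\bF',\qquad F=V(\Omega+\nu r_z),\qquad |\bF'|\le C|\bu| .
\end{equation}
Since $\|V\|_{L^2_x}\le z^{1/2}\|u_x\|_{L^2_{x,z}}$, it follows that
\begin{equation}\label{lower}
\|\pa_x^j\bu^a\cdot\nabla\bu\|_{L^2(\HH)}+\|\bu\cdot\nabla\pa_x^j\bu^a\|_{L^2(\HH)}\le C\|\bu\|_{H^1},\qquad j=0,1 .
\end{equation}
So \eqref{lin} is a lower order perturbation of the Stokes problem. For $\bff\in L^2$ it has a
unique solution in $L^2_tH^2\cap H^1_tL^2$.

\begin{theo}\label{linear}
Assume \eqref{M} and \eqref{close}. There are $K,C>0$ such that, under \eqref{regime}, the
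solution of \eqref{lin} satisfies
\[
\|\bu\|_y\le C\ep^{-1/2}\|\bff\|_y .
\]
\end{theo}

We may assume $\bff=\PP\bff$. Multiply $\bu,p,\bff$ by $e^{-\gamma t}$ and keep the same names,
so that $-\nu\pa_x^2$ becomes $\Lambda^2$. In the four lemmas below $\gamma$ is large, and $C$
does not depend on it. We measure the perturbation outside and inside the layer by
\[
E=\nu^{-1/4}\|\Lambda\bu\|_y,\qquad Z=\gamma^{1/2}N(u)+\nu^{1/2}N(u_x),
\]
where
\[
N(u)=\|\jz^{-1}u\|+\big\|\sup_z\jz^{-1}\|u\|_{L^2_x}\big\|_{L^2_t}.
\]
By \eqref{bounds},
\begin{equation}\label{Fbound}
\|\jz F\|+\|Vr_z\|\le CN(u_x)\le C\nu^{-1/2}Z .
\end{equation}

\begin{lemm}\label{lE}{\bf ($L^2$-estimate)}
We have $E\le C\gamma^{-1/4}Z+C\|\bff\|$.
\end{lemm}

\begin{proof}
The energy identity and \eqref{F} give
\[
\|\Lambda\bu\|_y^2\le C\|\bu\|_y^2+\ep\|\jz F\|N(u)+\|\bff\|_y\|\bu\|_y .
\]
The first term on the right is absorbed. The second is at most $C\ep(\gamma\nu)^{-1/2}Z^2$.
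Multiply by $\nu^{-1/2}$ and use $\ep\le\nu$.
\end{proof}

The field $\bu^a\cdot\nabla\bu-\bu\cdot\nabla\bu^a$ and the field $\pa_x^2\bu$ belong to $L^2_\sigma$. Hence
\[
\nabla p=-2\QQ(\bu\cdot\nabla\bu^a)+\ep^2\QQ\pa_y^2\bu .
\]
The last term is the gradient of the Stokes pressure, as in \cite{LLP}. We write accordingly
$p_x=P+q$, and we set
\[
H=\sup_z\|\Lambda^{-1}P\|_\Gamma+\|\Lambda^{-1}P_z\|
+\sup_z\|\Lambda^{-1}q\|_\Gamma+\|\Lambda^{-1/2}q\|+\|\Lambda^{-1/2}zq_z\| .
\]
From now on $g$ is defined by \eqref{g}, so that $g^\circ=u_z^\circ$.

\begin{lemm}\label{lH}{\bf (Estimate of the pressure)}
We have
\[
H\le C\Big(\frac\ep\nu Z+\gamma^{-1/2}E+\ep^{1/4}\|g^\circ\|_\Gamma\Big).
\]
\end{lemm}

\begin{proof}
Only the modes $k\ne0$ matter. We use $|k|\le\nu^{-1/2}\Lambda$ throughout.

Let $\QQ(F,0)=\nabla\pi$. Then $\Delta\pi=F_x$ and $\pi_y^\circ=0$. The Neumann Green function of
$k^2-\pa_y^2$ is bounded by $1/|k|$, so $|\hat\pi|\le\ep\int_0^\infty|\hat F|\,dz$. Also
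$\|\pi_z\|=\ep\|\pi_y\|\le\ep\|F\|$. By \eqref{Fbound},
\[
\sup_z\|\Lambda^{-1}\pi_x\|_\Gamma+\|\Lambda^{-1}\pi_{xz}\|\le C\ep\nu^{-1/2}\|\jz F\|\le C\frac\ep\nu Z .
\]

Let $\QQ\bF'=\nabla\pi'$, so that $\|\nabla\pi'\|_y\le C\|\bu\|_y\le C\nu^{1/4}\gamma^{-1/2}E$. We have
$|k|\sup_y|\hat\pi'|^2\le\|\widehat{\nabla\pi'}\|_{L^2_y}^2$ and $|k|^{1/2}\le\nu^{-1/4}\Lambda$. Therefore
\[
\sup_z\|\Lambda^{-1}\pi'_x\|_\Gamma+\|\Lambda^{-1}\pi'_{xz}\|
\le\big(\nu^{-1/4}+\nu^{-1/2}\ep^{1/2}\big)\|\nabla\pi'\|_y\le C\gamma^{-1/2}E .
\]
This bounds $P=-2(\pi+\pi')_x$.

The Stokes pressure is harmonic, and its derivative in $y$ on the wall is
$\ep^2v_{yy}^\circ=-\ep g_x^\circ$. Thus
\[
\hat q=-\ep|k|\,\widehat{g^\circ}\,e^{-\ep|k|z}.
\]
The norms of $\hat q$ and $z\hat q_z$ in $L^2_z$ are at most $(\ep|k|)^{1/2}|\widehat{g^\circ}|$. Since
$\ep|k|/\Lambda\le\ep\nu^{-1/2}\le\ep^{1/2}$, the three terms with $q$ are at most $C\ep^{1/4}\|g^\circ\|_\Gamma$.
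\end{proof}

The first equation of \eqref{lin} has the form required in Lemma \ref{ident}, with $\cL+\gamma$ acting on $u$ and $g$, and with
\[
S=\Omega+\ep\rho_y,\qquad f=f^\flat-P-q,\qquad f^\flat=f_1-\nu Vr_z .
\]
In \eqref{geq} the pressure creates a flux through the wall, which is too concentrated to
be treated in $L^2_z$ without loss. We therefore write $g=g_1+g_2$, where $g_1$ is the variational solution of
\begin{equation}\label{g1}
(\pa_t+a\pa_x-\pa_z^2+\Lambda^2)g_1=-q_z,\qquad (\pa_zg_1-q)^\circ=P^\circ,\qquad g_1|_{t=0}=0 .
\end{equation}
It exists in $L^2_tH^1$, because $q\in L^2$ and $P^\circ\in L^2_tH^{-1/2}_x$. Put $G=\int_0^zg_1\,dz'$.

\begin{lemm}\label{lwall}{\bf (Estimate of the wall part)}
We have
\[
\|g_1\|+\|g_1^\circ\|_\Gamma+\|z\pa_zg_1\|+\big\|\sup_z\|\Lambda G\|_{L^2_x}\big\|_{L^2_t}\le CH .
\]
\end{lemm}

\begin{proof}
Test \eqref{g1} against $\Lambda^{-1}g_1$. By Lemma \ref{comm},
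\begin{multline*}
\|\Lambda^{1/2}g_1\|^2+\|\Lambda^{-1/2}\pa_zg_1\|^2\le C\|\Lambda^{-1/2}g_1\|^2\\
+\|\Lambda^{-1/2}q\|\,\|\Lambda^{-1/2}\pa_zg_1\|+\|\Lambda^{-1}P^\circ\|_\Gamma\|g_1^\circ\|_\Gamma .
\end{multline*}
Moreover $\|g_1^\circ\|_\Gamma^2\le2\|\Lambda^{1/2}g_1\|\,\|\Lambda^{-1/2}\pa_zg_1\|$. Hence
\begin{equation}\label{w1}
\|\Lambda^{1/2}g_1\|+\|\Lambda^{-1/2}\pa_zg_1\|+\|g_1^\circ\|_\Gamma\le CH .
\end{equation}
The function $\phi=zg_1$ vanishes on the wall and solves
\[
(\pa_t+a\pa_x-\pa_z^2+\Lambda^2)\phi=-zq_z-2\pa_zg_1 .
\]
The right side is in $L^2$, so $\phi$ is the strong solution of this Dirichlet problem.
Testing against $\Lambda\phi$ and using Lemma \ref{comm} and \eqref{w1}, we get
\begin{equation}\label{w2}
\|\Lambda^{3/2}\phi\|+\|\Lambda^{1/2}\phi_z\|\le C\|\Lambda^{-1/2}(zq_z+2\pa_zg_1)\|\le CH .
\end{equation}
This bounds $z\pa_zg_1=\phi_z-g_1$. Finally, for each $t$ and $k$, splitting the integral at $z=1/\Lambda$ gives
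\[
\Lambda\int_0^\infty|\hat g_1|\,dz\le\Lambda^{1/2}\|\hat g_1\|_{L^2_z}+\Lambda^{3/2}\|z\hat g_1\|_{L^2_z}.
\]
With \eqref{w1} and \eqref{w2} this yields the bound for $G$.
\end{proof}

\begin{lemm}\label{lgood}{\bf (Estimate of the good unknown)}
Let $D^2=\|\Lambda g_2\|^2+\|\pa_zg_2\|^2$. Then
\begin{gather}
Z+\|g^\circ\|_\Gamma\le C(D+H),\label{Zb}\\
D\le C(H+\|\bff\|)+C(\gamma^{-1/2}+\nu^{1/2})(Z+E).\label{Db}
\end{gather}
\end{lemm}

\begin{proof}
The function $u-G$ vanishes on the wall and satisfies
\[
(\pa_z-\eta)(u-G)=g_2+\eta G .
\]
By \eqref{eta} and Lemma \ref{lwall}, $\|\Lambda(\eta G)\|\le CH$. Lemma \ref{hardy} with $m=0$ and
$j\le1$ then gives the bound for $Z$. Also
$\|g_2^\circ\|_\Gamma^2\le2\|g_2\|\,\|\pa_zg_2\|\le\gamma^{-1/2}D^2$, and \eqref{Zb} follows.

Subtracting \eqref{g1} from \eqref{geq}, we find
\[
\left\{\begin{array}{l}
(\cL+\gamma)g_2=(\pa_z-\eta)f^\flat-P_z+\eta(P+q)+R-b\,\pa_zg_1,\\
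(\pa_zg_2+\eta g+f^\flat)^\circ=0,\qquad g_2|_{t=0}=0 .
\end{array}\right.
\]
We test against $g_2$. The transport terms drop out, since $a_x+b_z=0$ and $b^\circ=0$.
The term with $P_z$ is at most $HD$, and the one with $\eta(P+q)$ is at most
\[
\|\jz^{-1}\Lambda^{-1}(P+q)\|\,\|\Lambda(\jz\eta g_2)\|\le CHD .
\]
Thus
\begin{equation}\label{De}
D^2\le C(\|f^\flat\|+H)D+C\|g^\circ\|_\Gamma\|g_2^\circ\|_\Gamma+\gamma^{-1/2}\|R-b\,\pa_zg_1\|\,D .
\end{equation}
Here $\|f^\flat\|\le\|\bff\|+C\nu^{1/2}Z$ by \eqref{Fbound}, and $\|b\,\pa_zg_1\|\le CH$. The boundary
term is at most $CHD+C\gamma^{-1/2}D^2$.

It remains to bound the four terms of \eqref{R}. In the first one, $\Omega$ cancels and leaves
\[
(S_z-\eta S)V=\ep\rho_{yy}v-\eta\rho_yv .
\]
Its norm is at most $C\ep^{1/2}\|v\|_y+C\sup_y\|v\|_\Gamma\le CE$, because
$\sup_y\|v\|_\Gamma^2\le2\|v\|_y\|u_x\|_y\le2E^2$. The second term is $\nu(2\eta_x-r_z)u_x$, of norm
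at most $C\nu^{1/2}Z$. The third is $2\eta_z(g_1+g_2+\eta u)$, of norm at most $C(H+D+Z)$.
In the fourth,
\[
a_{xz}=\Omega_x+\nu r_{xz}+\ep\rho_{xy},\qquad |\eta a_x|+|\cL\eta|\le C\jz^{-1},
\]
so its norm is at most $C(Z+E)$. Inserting these bounds in \eqref{De} proves \eqref{Db}.
\end{proof}

\noindent\underline{\bf Proof of Theorem \ref{linear}:}
The quantity $\Sigma=E+H+D+Z+\|g^\circ\|_\Gamma$ is finite for a strong solution. Applying in turn
Lemma \ref{lE}, Lemma \ref{lH}, \eqref{Db} and \eqref{Zb}, we obtain
\[
\Sigma\le C\|\bff\|+C\Big(\frac\ep\nu+\gamma^{-1/4}+\nu^{1/2}+\ep^{1/4}\Big)\Sigma .
\]
Fix $\gamma$ large and then $K$ large, so that the last term is at most $\Sigma/2$. Then
$\|\bu\|_y\le E\le C\ep^{-1/2}\|\bff\|_y$. Removing the weight $e^{-\gamma t}$ costs a factor $e^{\gamma T}$. \qed

\section{Iteration scheme for the approximate solution}\label{s4}

We now build an accurate approximate solution with the initial value $\bu^0(0)$. The
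spaces $\cX^n$ contain only one time derivative, so no further compatibility condition is needed.
Put
\[
\cN(\bu)=\pa_t\bu+\bu\cdot\nabla\bu-\nu\pa_x^2\bu-\ep^2\pa_y^2\bu .
\]
For $W=(\bw,h)$, let $d=w_1^\circ$ and define
\begin{align*}
\cN^e(W)&=\pa_t\bw+\bw\cdot\nabla\bw-\nu\pa_x^2\bw,\\
\cN^p(W)&=h_t-h_{zz}-\nu h_{xx}+(dh)_x+hh_x-\Big(zd_x+\int_0^zh_x\,dz'\Big)h_z .
\end{align*}
These are the Euler and Prandtl operators with horizontal viscosity. The next two lemmas
are proved in Section \ref{s7}.

\begin{lemm}\label{consist}
For $n\ge1$ and $W\in\cX^{n+5}$,
\[
\PP\cN(\bu[W])=\PP\Big(\cN^e(W)+\ep\mathbf R+\big(\cN^p(W)+\ep R',\,0\big)\Big).
\]
The map $\cR:W\mapsto(\mathbf R,R')$ is bounded and Lipschitz from bounded subsets of
$\cX^{n+5}$ to $\cF^n$, uniformly in $\ep$ and $\nu$.
\end{lemm}

\begin{lemm}\label{solver}
For each $n\ge6$ there is $n'$ with the following property. Let $s,\sigma\ge n'+2$, let
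$C_2>0$, and let $\nu$ be small. If $\|(\bF,f)\|_{\cF^{n'}}\le C_2\nu$, the problem
\[
\PP\cN^e(W)=\PP\bF,\qquad \cN^p(W)=f,\qquad W|_{t=0}=W_0|_{t=0}
\]
has a solution $W=\Psi(\bF,f)$ with $\|W-W_0\|_{\cX^n}\le C\nu$. On this ball, $\Psi$ is Lipschitz
from $\cF^{n'}$ to $\cX^n$, uniformly in $\nu$.
\end{lemm}

\begin{prop}\label{approx}
There are absolute constants $s,\sigma_0$ such that, under \eqref{M} with $\sigma\ge\sigma_0$ and for
small $\nu$, there is $W$ satisfying \eqref{close} for which $\bu^a=\bu[W]$ obeys
\[
\bu^a(0)=\bu^0(0),\qquad \|\PP\cN(\bu^a)\|_y+\|\pa_x\PP\cN(\bu^a)\|_y\le C\ep^{21}.
\]
\end{prop}

\begin{proof}
Define $W_{j+1}=\Psi(-\ep\cR(W_j))$ for $0\le j\le20$. Choose indices $n_{21}=6<n_{20}<\dots<n_0$ with
$n_j=n_{j+1}'+5$, and take $s=\sigma_0=n_0+2$. Since $\ep\le\nu$, the two lemmas give by induction
\[
\|W_{j+1}-W_0\|_{\cX^{n_{j+1}}}\le C\nu,\qquad \|W_{j+1}-W_j\|_{\cX^{n_{j+1}}}\le C\ep^j\nu .
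\]
Take $W=W_{21}$. By Lemma \ref{consist}, its residual is given by the pair
$\ep(\cR(W_{21})-\cR(W_{20}))$, which is $O(\ep^{21})$ in $\cF^1$.
\end{proof}

\section{Validity of the Prandtl expansion}\label{s5}

Let $\bu^a$ be given by Proposition \ref{approx}, and let $K$ be large. Put
\[
\cS=L^\infty_tH^1\cap L^2_tH^2,\qquad \|\bu\|_{\cS^1}=\|\bu\|_\cS+\|\bu_x\|_\cS,\qquad
\|\bff\|_{y,1}=\|\bff\|_y+\|\bff_x\|_y .
\]
We first upgrade Theorem \ref{linear} to these norms. The operator
$A=-\PP(\nu\pa_x^2+\ep^2\pa_y^2)$ with the no-slip condition is nonnegative and self-adjoint,
and $\ep\|\nabla\bu\|_{L^2}\le\|A^{1/2}\bu\|_{L^2}$. Pairing $A\bu$ with $-\bu_{xx}$ gives
$\nu\|\bu_{xx}\|_{L^2}\le\|A\bu\|_{L^2}$. The usual Stokes estimate then yields
$\ep^2\|\bu\|_{H^2}\le C(\|A\bu\|_{L^2}+\|\bu\|_{L^2})$. Maximal regularity for $A$ and \eqref{lower}
show that the solution of \eqref{lin} satisfies
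\[
\|\bu\|_\cS\le C\ep^{-2}\big(\|\bff\|_y+\|\bu\|_{L^2_tH^1}\big).
\]
By interpolation and Theorem \ref{linear},
\[
\|\bu\|_\cS\le C\ep^{-2}\|\bff\|_y+C\ep^{-4}\|\bu\|_y\le C\ep^{-5}\|\bff\|_y .
\]
Applying this to $\bu_x$ and using \eqref{lower} again, we obtain
\begin{equation}\label{strong}
\|\bu\|_{\cS^1}\le C\ep^{-10}\|\bff\|_{y,1}.
\end{equation}
We also have
\begin{equation}\label{prod}
\|\bu\|_{L^\infty}\le C\|\bu\|_{\cS^1},\qquad \|\bu\cdot\nabla\bu'\|_{y,1}\le C\|\bu\|_{\cS^1}\|\bu'\|_{\cS^1}.
\end{equation}

\smallskip
\noindent\underline{\bf Proof of Theorem \ref{main}:}
Let $\bd=\bu_0-\bu^0(0)$, regarded as constant in time, and look for $\bu=\bu^a+\bd+\bv$. Then $\bv$
must solve \eqref{lin} with the source
\[
-\PP\cN(\bu^a)-\cN'(\bu^a)\bd-(\bd+\bv)\cdot\nabla(\bd+\bv),
\]
where $\cN'$ is the derivative of $\cN$. By \eqref{lower},
$\|\cN'(\bu^a)\bd\|_{y,1}\le C\|\bd\|_{H^3}\le C\ep^{21}$. By \eqref{strong}, \eqref{prod} and
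Proposition \ref{approx}, the resulting map sends a ball of radius $C\ep^{11}$ in $\cS^1$ into itself,
with Lipschitz constant $O(\ep)$. Its fixed point gives the solution of \eqref{NS}, and
$\|\bu-\bu^a\|_{\cS^1}\le C\ep^{11}$.

By \eqref{close}, $\bu^a-\bu^e-(u^b,0)$ is $O(\nu)$ in $L^\infty_t(L^2\cap L^\infty)$, and
$\|(a_z-\Omega)^\circ\|_\Gamma\le C\nu$. This proves (1). The same estimates applied to the difference of
two fixed points prove (2). \qed

\section{Instability below the threshold}\label{s6}

\subsection{An unstable monotonic layer}
We perturb a vortex sheet, in the spirit of \cite{DH}.

\begin{lemm}\label{rayleigh}
There is a smooth, even, positive function $\Omega_0$, equal to a multiple of $\jz^{-\sigma}$ for large
$z$, such that $\bar U=\int_0^z\Omega_0$ tends to $1$ and the Rayleigh problem
\[
(\bar U-c)(\psi''-\psi)=\bar U''\psi,\qquad \psi(0)=0,
\]
has a nonzero exponentially decaying solution for some $c$ with $\operatorname{Im}c>0$.
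\end{lemm}

\begin{proof}
With $\psi=(\bar U-c)\xi$ the equation becomes
\[
\xi'=(\bar U-c)^{-2}\zeta,\qquad \zeta'=(\bar U-c)^2\xi .
\]
This system makes sense whenever $0\le\bar U\le1$, $1-\bar U\in L^1$ and $\operatorname{Im}c>0$. A Volterra
equation gives a unique solution asymptotic to $e^{1-z}(1,-(1-c)^2)$. It is holomorphic in $c$, and it depends
continuously on $1-\bar U\in L^1$, locally uniformly in $c$. For the step $\bar U=\mathbf 1_{z>1}$,
\[
\xi(0)=\cosh1+c^{-2}(1-c)^2\sinh1,
\]
which vanishes at $c=(1-i\sqrt{\coth1})^{-1}$. By Hurwitz's theorem a zero persists for all $\bar U$
close to the step in $L^1$. Take for $\Omega_0$ a narrow bump at $\pm1$ plus a small multiple of $\jz^{-\sigma}$.
\end{proof}

Let $u^p(t,z)$ solve the heat equation with the odd initial value $\bar U$, and let $\bu^e=(1,0)$. The
heat kernel formula shows that \eqref{M} holds on $[0,1]$, and $\bu^0=(u^p,0)$ solves \eqref{NS}. Put
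$\kappa_0=\operatorname{Im}c$, fix $0<\kappa<\kappa_0$, and let $\nu=\kappa\ep$.

Since $1/\ep$ is an integer, we may consider perturbations of period $2\pi\ep$ in $x$. After dividing
$t,x,y$ by $\ep$, they solve on $\HH$
\begin{equation}\label{resc}
\pa_t\bw+U^\ep\bw_x+(w_2U^\ep_z,0)+\mu\,\bw\cdot\nabla\bw+\nabla p=\kappa\bw_{xx}+\ep\bw_{zz},
\end{equation}
with $\nabla\cdot\bw=0$, $\bw^\circ=0$ and $U^\ep=u^p(\ep t,z)$. Here $\mu=1$ for the nonlinear problem and
$\mu=0$ for the linearized one. In the rest of this section, $\|\cdot\|$ is the norm of $L^2(\HH)$ in
these variables, and constants may depend on $\kappa$.

\subsection{An invariant cone}
Let $S(t)$ be the semigroup on $L^2_\sigma$ generated by
\[
\bw\mapsto\kappa\bw_{xx}-\PP\big(\bar U\bw_x+(w_2\Omega_0,0)\big).
\]
On each Fourier mode the generator is bounded. The term with $\Omega_0$ is compact there, because
$\pa_zw_2=-\pa_xw_1$ and $\Omega_0$ decays, and the rest is dissipative. On the modes $|k|>L$, the norm
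of $S(1)$ tends to zero as $L\to\infty$. Hence $S(1)$ is a contraction plus a compact operator.
By Lemma \ref{rayleigh}, it has an eigenvalue of modulus $e^{\kappa_0-\kappa}>1$.

So there are $1<\rho_1<\rho_2$ and a nonzero real spectral projection $\Pi$ of finite rank such that, for integers $n\ge0$,
\[
\|\Pi S(n)\bw\|\ge C_3^{-1}\rho_2^n\|\Pi\bw\|,\qquad \|(1-\Pi)S(n)\bw\|\le C_3\rho_1^n\|\bw\| .
\]
Fix $n$ so large that
\begin{equation}\label{n}
\frac{\rho_2^n}{2C_3}\ge\max\big\{2(C_3\rho_1^n+1),\ 3\|\Pi\|\big\},
\end{equation}
and let $\mathcal C=\{\bw:\|\bw\|\le2\|\Pi\bw\|\}$. We use the classical cone argument for instability,
cf. \cite{He}. It is combined with weak convergence, since the limit $\ep\to0$ is singular.

\begin{lemm}\label{cone}
There is $\delta\in(0,1/2)$ with the following property. If $\bw$ solves \eqref{resc}, $\bw(t_0)\in\mathcal C$,
and $\ep$, $\ep t_0$ and $\mu\|\bw(t_0)\|$ are at most $\delta$, then
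\[
\bw(t_0+n)\in\mathcal C,\qquad \|\Pi\bw(t_0+n)\|\ge2\|\Pi\bw(t_0)\| .
\]
\end{lemm}

\begin{proof}
Suppose not. After a shift in time and a normalization, we get solutions $\bw^j$ on $[0,n]$ that violate
the conclusion, with $\bw^j(0)\in\mathcal C$ and $\|\bw^j(0)\|=1$. Their equations have coefficients
$\ep_j\to0$, $\mu_j\to0$, and $U^j\to\bar U$ in $L^\infty_tW^{1,\infty}$. The energy inequality reads
\begin{equation}\label{en}
\|\bw^j(t)\|^2+2\kappa\int_0^t\|\bw^j_x\|^2\le1-2\int_0^t\!\!\int_\HH U^j_zw^j_1w^j_2 .
\end{equation}
Thus $\bw^j$ is bounded in $L^\infty_tL^2$, and $\bw_x^j$ is bounded in $L^2_tL^2$. Divergence free fields
in $C_c^\infty(\HH)$ are dense in $L^2_\sigma$. Testing the equation against them, we see that along a
subsequence $\bw^j(t)\rightharpoonup\bw(t)=S(t)\bw(0)$ for every $t$. Hence
$\Pi\bw^j(t)\to\Pi\bw(t)$, $\|\bw(0)\|\le1$ and $\|\Pi\bw(0)\|\ge1/2$.

The integral on the right of \eqref{en} converges. Indeed, the modes $|k|>L$ contribute $O(L^{-2})$.
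On each of the other modes, $\hat w_2^j(t)$ is bounded in $H^1_z$, so $\Omega_0\hat w_2^j(t)$ converges
strongly in $L^2_z$. Comparing \eqref{en} with the energy identity for $\bw$, we obtain
\[
\limsup_j\|\bw^j(n)\|^2\le\|\bw(n)\|^2+1 .
\]
Let $M=\|\Pi\bw(n)\|$, so that $M\ge\rho_2^n/(2C_3)$. By \eqref{n},
\[
\limsup_j\|\bw^j(n)\|\le M+C_3\rho_1^n+1\le\tfrac32M,\qquad \lim_j\|\Pi\bw^j(n)\|=M\ge3\|\Pi\| .
\]
So the conclusion holds for large $j$, a contradiction.
\end{proof}

\noindent\underline{\bf Proof of Theorem \ref{sharp}:}
The cone $\mathcal C$ has interior points, so it contains a nonzero $\bw_0\in C_c^\infty(\HH)$.

(1) Take $\mu=1$ and $\bw(0)=\ep^{N+m}\bw_0$. In the original variables, this has norm
$O(\ep^{N+1})$ in $H^m$. We may assume $N\ge1$. By Lemma \ref{cone}, after $O(|\log\ep|)$ steps we reach a time at which
$\bw\in\mathcal C$ and $\|\bw\|>\delta$. The operator $\Pi$ is given by scalar products with finitely many $L^2$
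functions. Approximating them by functions of compact support gives
\[
\|\Pi\bw\|\le\tfrac14\|\bw\|+C\|\bw\|_{L^\infty}.
\]
On $\mathcal C$ this implies $\|\bw\|\le4C\|\bw\|_{L^\infty}$, and (1) follows.

(2) Take $\mu=0$ and $\bw(0)=\bw_0$. Lemma \ref{cone} can be applied at least $\delta/(n\ep)$ times, which gives
a growth $2^{\delta/(n\ep)}$ before time $1$ in the original variables. Replacing $\kappa$ by
$\kappa'\le\kappa$ multiplies the $k$-th mode by $e^{(\kappa-\kappa')k^2t}\ge1$, so the growth persists for
all $\nu\le\kappa\ep$. Returning to the original variables changes the norms only by powers of $\ep$.
Finally, the solution map of \eqref{NS} is differentiable for fixed $\ep$ and $\nu$, so a Lipschitz
bound would pass to the linearized equations. \qed

\section{Proof of some technical estimates}\label{s7}

\noindent\underline{\bf Proof of Lemma \ref{comm}:}
We have $\Lambda(k)\le(1+|k-l|)\Lambda(l)$ and $|\pa_k\Lambda^\alpha|\le\Lambda^\alpha/|k|$. Using the second
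bound when $|k-l|\le|l|/2$ and the first one otherwise, we get
\[
|\Lambda^\alpha(k)-\Lambda^\alpha(l)|\,|l|\le C(1+|k-l|)^2\Lambda^\alpha(l).
\]
By Young's inequality, $\|[\Lambda^\alpha,a]f_x\|_{L^2}\le C\|a\|_{H^3}\|\Lambda^\alpha f\|_{L^2}$. The remaining term
$\langle a\pa_x\Lambda^\alpha f,\Lambda^\alpha f\rangle$ is integrated by parts. \qed

\medskip
\noindent\underline{\bf Proof of Lemma \ref{consist}:}
Write $\bu[W]=\tilde\bw+(h,\ep\tilde h)$, where
\[
\tilde\bw=\bw+\ep\nabla^\perp(\chi I_h),\qquad \tilde h=\int_z^\infty h_x\,dz' .
\]
We sort the terms of $\cN(\bu[W])$ into three groups.

The terms that involve only $\tilde\bw$ equal $\cN^e(W)+\ep\mathbf R$. Here $\mathbf R$ is bounded in $L^2_tH^n$,
since $I_h$ is bounded in $H^1_tH^{n+5}_x$.

Every other term contains a decaying factor, and we regard it as a profile by setting $y=\ep z$.
The vertical component of these terms is a profile $R_2$ with $|R_2|_{n+1}\le C$. We write
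\[
(0,R_2)=-\nabla\Big(\ep\int_z^\infty R_2\,dz'\Big)+\Big(\ep\int_z^\infty\pa_xR_2\,dz',\,0\Big).
\]
The gradient is annihilated by $\PP$, and the rest goes into $\ep R'$.

The horizontal component is
\[
h_t-h_{zz}-\nu h_{xx}+(\tilde w_1h)_x+hh_x+(\ep^{-1}\tilde w_2+\tilde h)h_z+\ep\tilde h\,\pa_y\tilde w_1 .
\]
By Taylor's formula and $\pa_yw_2=-\pa_xw_1$,
\[
\tilde w_1=d+O(\ep\jz),\qquad \ep^{-1}\tilde w_2+\tilde h=-zd_x-\int_0^zh_x\,dz'+O(\ep\jz^2),
\]
uniformly in $t$, together with $n+1$ derivatives in $x$. So the horizontal component is $\cN^p(W)$ plus
$\ep$ times a profile bounded in $|\cdot|_n$. All remainders are sums of linear and bilinear expressions
in $W$ with these bounds, which gives the Lipschitz property. \qed

\medskip
\noindent\underline{\bf Proof of Lemma \ref{solver}:}
Put $J=n+2$ and $m=2n+5$.

\emph{Step 1. The outer flow.}
The equation for $\bw$ does not involve $h$. The operator $\nu\pa_x^2$ commutes with $\PP$ and is
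nonpositive on every $H^l$. So the classical $H^l$ theory of the Euler equations \cite{Te}, $l\ge3$,
applies uniformly in $\nu$. For $Y=\|\bw-\bu^e\|_{H^l}$ it gives
\[
Y'\le C(1+Y)Y+C\nu\|\bu^e_{xx}\|_{H^l}+C\|\bF\|_{H^l},\qquad Y(0)=0 .
\]
For small $\nu$ the solution therefore exists on $[0,T]$, and $Y\le C\nu$. It is Lipschitz in $\bF$ with the
loss of one derivative, and $\pa_t\bw$ is estimated from the equation. Taking $l$ large, we find that
$\tilde d=d-U$ is $O(\nu)$ in $H^1_tH^{m+2}_x$ and vanishes at $t=0$.

\emph{Step 2. A linear estimate in the layer.}
Let $a=u^p+\tilde d$ and $b=-\int_0^za_x\,dz'$, so that $a_z=\Omega$. With $\cL$ as in Lemma \ref{ident}, consider
\begin{equation}\label{Mphi}
\cM\phi:=\cL\phi+a_x\phi-\Omega\int_0^z\phi_x\,dz'=f_0,\qquad \phi^\circ=0,\qquad\phi|_{t=0}=0 .
\end{equation}
For $g=\phi_z-\eta\phi$, define
\begin{align*}
\|\phi\|_X&=\sum_{j\le J}\Big(\|\jz^{m-j}\pa_x^jg\|_{L^\infty_tL^2_{x,z}}+\|\jz^{m-j}\pa_x^j(g_z,\sqrt\nu g_x)\|\Big),\\
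\|f_0\|_{X'}&=\sum_{j\le J}\|\jz^{m-j}\pa_x^jf_0\| .
\end{align*}
We claim that \eqref{Mphi} has a unique solution and that
\begin{equation}\label{Mest}
\|\phi\|_X\le C\|f_0\|_{X'} .
\end{equation}
By Lemma \ref{ident} with $S=\Omega$,
\[
\cL g=(\pa_z-\eta)f_0+c_1g+c_2\phi+2\nu\eta_x\phi_x,\qquad (g_z+\eta g+f_0)^\circ=0,
\]
where $|\pa_x^ic_1|+\jz|\pa_x^ic_2|\le C$ for $i\le J$. Apply $\pa_x^j$ and test against
$\jz^{2(m-j)}\pa_x^jg$. The terms are handled as follows.
\begin{itemize}
\item Derivatives of the weight are harmless, since $|b|\le Cz$.
\item For $i\ge1$, the commutator $\pa_x^ia\,\pa_x^{j-i+1}g$ has at most $j$ derivatives on $g$. The
commutator $\pa_x^ib\,\pa_x^{j-i}g_z$ is bounded by $Cz|\pa_x^{j-i}g_z|$, and so it is controlled by the
dissipation at level $j-i$, which carries a larger weight.
\item The terms with $\phi$ are bounded by Lemma \ref{hardy}. The top order part of
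$\nu\pa_x^j(\eta_x\phi_x)$ is absorbed by the horizontal dissipation.
\item The term $\pa_x^j\pa_zf_0$ is integrated by parts, and its boundary value cancels by the boundary
condition. The remaining boundary term, with $\pa_x^j(\eta g)$, is absorbed by the trace inequality.
\end{itemize}
Gronwall's lemma and induction on $j$ give \eqref{Mest}, and hence uniqueness. For existence,
replace $b$ by $\chi(z/L)b$. Then \eqref{Mphi} is uniformly parabolic with bounded coefficients, and the
integral term is of first order, so it is solvable in the weighted spaces. The proof of \eqref{Mest} is
uniform in $L$, and we let $L\to\infty$.

\emph{Step 3. The nonlinear equation in the layer.}
Let $B(\phi,\phi')=\phi\phi'_x-\phi'_z\int_0^z\phi_x\,dz'$. Then
\begin{equation}\label{B}
\|B(\phi,\phi')\|_{X'}\le C\nu^{-1/2}\|\phi\|_X\|\phi'\|_X .
\end{equation}
To see this, use the Leibniz rule and Lemma \ref{hardy}, and put the factor with fewer
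$x$-derivatives in $L^\infty_x$. At most one factor has $j+1$ derivatives, and the horizontal
dissipation bounds it at the cost of $\nu^{-1/2}$. In $\phi\phi'_x$, the decay of one factor makes up for
the power of $\jz$ lost in Lemma \ref{hardy} by the other. In the second term, the integral is bounded in $z$ and
$\phi_z'$ has the same weight as its good unknown. The same bounds hold if a factor is replaced
by $\ell=\tilde d\,e^{-z}$, with $C\nu$ in place of its norm.

We look for $h=u^b-\ell+\phi$ with $\phi^\circ=0$, so that $h^\circ=-d$. By \eqref{Pr}, the equation
$\cN^p(W)=f$ becomes
\[
\cM\phi=f+\nu u^b_{xx}-(\tilde d\,u^b)_x+z\tilde d_x\Omega+\cM\ell-B(\phi-\ell,\phi-\ell).
\]
For $n'$ large, the terms on the right that do not contain $\phi$ are $O(\nu)$ in $X'$. By \eqref{Mest} and
\eqref{B}, this defines a contraction on a ball of radius $C\nu$ in $X$, with constant $O(\nu^{1/2})$.
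Lemma \ref{hardy} bounds $|\phi|_n+|\phi_z|_n+|\phi_{zz}|_n$ by $C\nu$, and the equation then bounds
$|\phi_t|_n$. Thus $\|W-W_0\|_{\cX^n}\le C\nu$.

It remains to prove the Lipschitz property. Increase $n'$ so that the construction also works with $(J+2,m+3)$ in place of
$(J,m)$, and let $\phi_1,\phi_2$ be two solutions. Their difference solves \eqref{Mphi} for the first
operator $\cM_1$. The source contains the difference of the right sides above and the term
$(\cM_2-\cM_1)\phi_2$. The latter is bounded in $X'$ by $C\|\tilde d_1-\tilde d_2\|_{H^1_tH^{m+2}_x}$,
thanks to the higher bound on $\phi_2$. The quadratic terms are absorbed as before, and
\eqref{Mest} together with Step 1 completes the proof. \qed

\end{document}
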